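\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\topo}{\mathrm{top}}
\newtheorem*{qu*}{Question}
\newtheorem{mainthm}{\sc Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title[Volume growth of link complements]{Topological entropy and volume growth of link complements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\varphi$ be a smooth flow without fixed points on a closed oriented $3$-manifold $M$. We show that the topological entropy of $\varphi$ agrees, up to universal multiplicative constants, with the maximal rate at which the hyperbolic volume of $M\setminus\cL$ grows with the total period of a link $\cL$ of periodic orbits. In particular, positive entropy is equivalent to linear growth of these volumes. No global section, hyperbolicity or contact structure is assumed. The upper bound for the volume extends the Kojima--McShane inequality to flows. The lower bound comes from Dehn filling the Fried surfaces in the horseshoes constructed by Meiwes.
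\end{abstract}

\maketitle

\section{Introduction and main results}

Periodic orbits of a flow in dimension three are knots, and one may ask how much of the dynamics is recorded by the way they are knotted and linked. For suspensions of surface diffeomorphisms there is a classical answer. By Katok's theorem \cite{Ka} and Nielsen--Thurston theory, a smooth diffeomorphism has positive topological entropy if and only if some finite invariant set has a braid type with a pseudo-Anosov component, see \cite{Boy}. Equivalently, the complement of some link of periodic orbits in the mapping torus has a hyperbolic piece. Kojima and McShane \cite{KM} made one direction quantitative, see also \cite{BB}: a pseudo-Anosov map $\psi$ of a surface $S$ satisfies
\begin{equation}\label{eq:KM}
\Vol(M_\psi)\le 3\pi\,|\chi(S)|\,h_\topo(\psi).
\end{equation}

Much less is known for general flows. Franks and Williams \cite{FW} proved that a flow on $S^3$ with positive entropy has periodic orbits of infinitely many knot types. The converse is false, since an integrable flow can carry infinitely many torus knots. Nor can a single knot serve as a certificate, because every knot is a periodic orbit of some flow with zero entropy, see the discussion in \cite[\S1.2]{Me}. This leaves the following problem.

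\begin{qu*}
Is there a condition on the link types of periodic orbits that is equivalent to positive topological entropy for all smooth flows on closed $3$-manifolds? Does \eqref{eq:KM} have an analogue, and a converse, for flows without a global section?
\end{qu*}

The purpose of this article is to answer both parts affirmatively for flows without fixed points.

\subsection{Volume growth}
Throughout, $M$ is a closed connected oriented $3$-manifold, $\varphi$ is a $C^\infty$ flow on $M$ without fixed points, and $h=h_\topo(\varphi)$. For a link $\cL$ of periodic orbits, let $\per(\cL)$ be the sum of the minimal periods of its components. Let $\Vol(M\setminus\cL)$ be the total volume of the hyperbolic pieces in the geometric decomposition of its complement. We put
$$\cV(\varphi):=\limsup_{\per(\cL)\to\infty}\frac{\Vol(M\setminus\cL)}{\per(\cL)},$$
and $\cV(\varphi):=0$ if there are only finitely many periodic orbits.

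\begin{mainthm}\label{thm:A}
There are universal constants $0<c_*<C_*$ such that, for all $M$ and $\varphi$ as above,
$$c_*\,h_\topo(\varphi)\le\cV(\varphi)\le C_*\,h_\topo(\varphi).$$
\end{mainthm}

\begin{cor}
The flow $\varphi$ has positive topological entropy if and only if there are $a>0$ and links $\cL_k$ of periodic orbits with $\per(\cL_k)\to\infty$ and $\Vol(M\setminus\cL_k)\ge a\,\per(\cL_k)$.
\end{cor}

Thus one sequence of links with linear volume growth forces entropy for any flow that carries it with comparable periods. Nothing needs to be known about the other orbits.

\begin{rem}
The closest earlier result is due to Meiwes \cite{Me}. It recovers $h$ by counting the free homotopy classes in the complement of a fixed link that contain exactly one periodic orbit. For Reeb flows, single links can force entropy \cite{AP}.

For geodesic flows of hyperbolic surfaces, a linear upper bound for the volume was proved in \cite{BPS}, and lower bounds in \cite{RM,CKMV}. For hyperbolicity of orbit complements in Anosov flows see \cite{FPS}. Inequalities opposite to \eqref{eq:KM} for a single mapping torus need extra hypotheses, see \cite{Liu}. We are not aware of an earlier comparison of volume with entropy, in either direction, for general flows.
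\end{rem}

\begin{rem}
The links in our lower bound have many components. We do not prove that single orbits suffice, nor that $\cV(\varphi)/h$ is independent of $\varphi$.
\end{rem}

\subsection{Grid diagrams in horseshoes}
A \emph{grid diagram of size $m$} is an $m\times m$ array with two marked cells in every row and every column. Joining the marks in each row and each column, with vertical segments passing over horizontal ones, gives a link in $S^3$. The \emph{arc index} of a link is the least size of such a diagram \cite{Cr}.

Ghrist \cite{Gh} found special flows that contain all links. The next result says that, as far as volume is concerned, every flow with positive entropy behaves in this way, with a bound on the period.

\begin{mainthm}\label{thm:B}
Let $0<\varepsilon<h$. There are arbitrarily large integers $m$ with the following property. For every link $K\subset S^3$ of arc index at most $m$, there is a link $\cL$ of periodic orbits of $\varphi$ with
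$$\Vol(M\setminus\cL)\ge\Vol(S^3\setminus K),\qquad \per(\cL)\le\frac{10\,m\log m}{h-\varepsilon}.$$
\end{mainthm}

The lower bound in Theorem \ref{thm:A} follows from this and from a purely topological statement.

\begin{prop}\label{prop:grid}
There is $c_1>0$ such that, for all large $m$, some link $K\subset S^3$ of arc index at most $m$ satisfies $\Vol(S^3\setminus K)\ge c_1m\log m$.
\end{prop}

Let us describe the proofs. The central idea of \cite{Me} is to find a horseshoe of almost full entropy at the first return to a section, and to extend its rectangles to disjoint pairs of pants bounded by periodic orbits, following Fried \cite{Fr}. There these surfaces are used to separate homotopy classes. Here we Dehn fill their boundaries, which turns them into spheres. Cutting along the spheres removes all influence of the ambient manifold. What remains of the horseshoe is an array of rows and columns, into which any grid diagram can be written.

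For the upper bound we express the volume as an $L^2$-torsion \cite{LS}. The flow gives a presentation of the link group whose Fox matrix is $I-A$, up to an error of small rank. Using Yomdin's theorem we show that, again up to small rank, the powers of $A$ grow no faster than the entropy allows. Estimating $L^2$-torsion through powers of a Fox matrix is familiar for mapping tori, see \cite{Cl}. The new difficulty is that the return map is discontinuous.

\textbf{Organization of the paper:} Section \ref{sec:prelim} collects what we need on volumes, determinants and horseshoes. In Section \ref{sec:lower} we prove Theorem \ref{thm:B}, Proposition \ref{prop:grid} and the lower bound. Section \ref{sec:upper} contains the proof of the upper bound.

\section{Preliminaries}\label{sec:prelim}

\subsection{Volume}
Let $Y$ be a compact oriented $3$-manifold with empty or toroidal boundary. Then $\Vol(Y)=v_3\|Y,\partial Y\|$, where $\|\cdot\|$ is the simplicial volume and $v_3$ is the volume of a regular ideal tetrahedron. We use the following facts \cite{Gr1,So,Th1,BBF}.
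\begin{enumerate}[(V1)]
\item $\Vol$ is additive under connected sums and under gluing along $\pi_1$-injective tori. It vanishes on Seifert manifolds and is multiplicative under finite covers.
\item $\Vol$ does not increase under Dehn filling.
\item $\Vol(Y)$ is at most $v_3$ times the number of tetrahedra in any triangulation of $Y$.
\end{enumerate}

The next lemma is the version for general manifolds of Adams' additivity theorem \cite{Ad}.

\begin{lem}\label{lem:pants}
Let $S\subset Y$ be a disjoint union of properly embedded $\pi_1$-injective pairs of pants that splits $Y$ into $Y_0$ and $Y_1$. Let $DY_i$ be the double of $Y_i$ along $S$. Then $\Vol(Y)=\frac12\Vol(DY_0)+\frac12\Vol(DY_1)$.
\end{lem}

\begin{proof}
Reducing spheres can be chosen disjoint from $S$, so by (V1) we may assume that $Y$ is irreducible. Isotope the JSJ tori so that they meet $S$ in as few curves as possible. These curves are essential, hence boundary parallel in $S$. They cut $S$ into pants and annuli that are essential in the JSJ pieces.

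A hyperbolic piece contains no essential annuli, and the pants in it are totally geodesic \cite{Ad}. It is therefore cut into products and parts with geodesic boundary. The doubles of the latter are hyperbolic and have twice their volume. In a Seifert piece the surfaces are vertical or horizontal, so the parts have Seifert doubles. In $DY_0\sqcup DY_1$ all these doubles are glued along $\pi_1$-injective tori, and (V1) applies.
\end{proof}

\subsection{Determinants}
Now let $Y$ be connected and irreducible, with non-empty incompressible toroidal boundary, and put $G=\pi_1(Y)$. This group is torsion-free. Matrices over $\mathbb{C}G$ act on row vectors with entries in $\ell^2(G)$. By rank and $\det$ we mean von Neumann rank and Fuglede--Kadison determinant, see \cite{Lu}. Rows are \emph{independent} if the matrix they form is injective. The determinant is multiplicative on injective square matrices. We use three theorems.
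\begin{enumerate}[(L1)]
\item Take the Fox matrix of a presentation of $G$ whose $2$-complex is simple homotopy equivalent to $Y$, and delete the column of a non-trivial generator. The result $\Delta_0$ is square and injective, and $\Vol(Y)=6\pi\log\det\Delta_0$. See \cite{LS} and \cite[Chapter 4]{Lu}.
\item Every matrix over $\Z G$ has $\det\ge1$, as $G$ is residually finite \cite[Chapter 13]{Lu}.
\item The rank of every matrix over $\Z G$ is an integer. This is the Atiyah conjecture for $G$, see \cite[\S3]{FL}.
\end{enumerate}

\begin{lem}\label{lem:det}
Let $X$ be a finite connected $2$-complex with $\pi_1(X)=G$, and let $\partial_2$ be the second boundary matrix of its universal cover. Delete the columns of a maximal tree and of one further edge that represents a non-trivial element. Then any independent set of rows of $\partial_2$ can be completed by further rows to an injective square matrix $\Delta$, and
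$$\Vol(Y)\le6\pi\log\det\Delta.$$
\end{lem}

\begin{proof}
No non-zero $\ell^2$-cycle is supported on the lifts of the deleted edges. Hence independent rows remain independent after the deletion.

Collapse the tree, and compare the resulting presentation with one as in (L1). Adding a generator together with its defining relator enlarges the matrices triangularly, and affects neither injectivity nor determinants. So we may let the two presentations have the same generators. Then the rows of each Fox matrix are $\Z G$-combinations of the rows of the other.

In particular the reduced matrix $\partial_2$ has full column rank. By (L3), adding a row raises the rank by $0$ or $1$, so the completion $\Delta$ exists. Finally $\Delta=E\Delta_0$ for an injective square matrix $E$ over $\Z G$, and $\det E\ge1$ by (L2).
\end{proof}

\subsection{The horseshoes of Meiwes}
The following statement summarizes the part of \cite[\S\S3.2--3.4]{Me} that we need.

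\begin{prop}[Meiwes]\label{prop:horse}
Let $0<\varepsilon<h$. For arbitrarily large integers $m$, and with $\tau=\log m/(h-\varepsilon)$, there are a rectangular local section $Q$ with first return map $f$, disjoint rectangles $D_1,\dots,D_m\subset Q$, and surfaces $F_1,\dots,F_m$ with the following properties.
\begin{enumerate}[(i)]
\item The map $f$ is continuous on each $D_i$. The \emph{columns} $D_j$ and the \emph{rows} $f(D_i)$ form a rectangular grid: every row crosses every column, and the ends of all of them protrude beyond the grid.
\item Every periodic sequence in $\{1,\dots,m\}$ is the itinerary of a periodic orbit whose return times to $Q$ are at most $\tau$.
\item The $F_i$ are pairwise disjoint embedded pairs of pants. Each is bounded by three periodic orbits of total period at most $8\tau$.
\item $F_i$ is the union of $D_i$ and the two bands swept out by the long sides of $D_i$ up to their second return to $Q$. At the first return these sides are the ends of the row $f(D_i)$. At the second they are the ends of the column $D_i$.
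\end{enumerate}
\end{prop}

We indicate where the bounds on the periods come from. In the notation of \cite{Me}, the number of symbols is at least $e^{N(\hat h-2\delta)}$ by Lemma 3.8 there. By Theorem 3.3(vi) there and the H\"older continuity of the roof function, the return times are at most $N(\hat h+\delta)/h+O(1)$. Here $\delta$ is as small as we like, and $N$ runs through an infinite set. The three boundary orbits of $F_i$ return to $Q$ two, two and four times.

\section{Links of large volume}\label{sec:lower}

\subsection{Filling the Fried surfaces}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Take $m$ from Proposition \ref{prop:horse}. Removing split unknotted components of $K$ does not change the volume or increase the arc index. So we may assume that the exterior of $K$ has incompressible boundary. Choose a grid diagram of $K$ of size $m'\le m$, and keep only $m'$ of the symbols.

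Identify the array of the diagram with the array of cells $f(D_i)\cap D_j$, respecting the order of the rows and the order of the columns. Regard a mark in the cell $f(D_i)\cap D_j$ as an arrow $i\to j$. Every symbol has two incoming and two outgoing arrows, so the arrows can be partitioned into cycles. By (ii) we obtain a link $\cL'$ of periodic orbits that meets $Q$ exactly once in each marked cell, and nowhere else. Put
$$\cL=\cL'\cup\bigcup_i\partial F_i.$$
Then $\per(\cL)\le 2m'\tau+8m'\tau\le10m\tau$.

By (iv), $\cL'$ misses the bands of $F_i$, so it meets $F_i$ exactly in its two points on $D_i$. Dehn fill the components of each $\partial F_i$ along the slopes given by $F_i$. In the resulting closed manifold $M'$, the surfaces $F_i$ extend to disjoint spheres $S_i$, each meeting $\cL'$ twice. By (V2),
\begin{equation}\label{eq:fill}
\Vol(M\setminus\cL)\ge\Vol(M'\setminus\cL').
\end{equation}

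Cut $M'$ along all the $S_i$, and cap each new boundary sphere with a ball containing an unknotted arc. This gives a link $\cL''$ in a closed manifold $M''$. We claim that $\cL''$ lies in a ball, and is there a copy of $K$ or of its mirror image.

Let $Q'\subset Q$ be the disc bounded by the outermost rows and columns. By (i) and (iv), for small $\eta>0$ the flow box $\varphi^{[-\eta,-\eta/2]}(Q')$ misses all the spheres. We move the caps into this box.

The cap on the incoming side of $S_j$ is isotopic to an arc that joins the two marks of column $j$ inside $\varphi^{-\eta/2}(D_j\cap Q')$. For the cap on the outgoing side of $S_i$, choose an arc in $f(D_i)\cap Q'$ that joins the two marks of row $i$. The cap is isotopic to the preimage of this arc in $D_i$. Push it forward along the flow until it lies in $\varphi^{-\eta}(Q')$. As $f$ is a first return map, it meets no sphere and no other strand on the way. Now $\cL''$ consists of the row arcs at level $-\eta$, the column arcs at level $-\eta/2$, and short orbit segments through the marks. This proves the claim.

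Hence the exterior $E''$ of $\cL''$ is the connected sum of $M''$ and the exterior of $K$, up to orientation. In particular $\Vol(E'')\ge\Vol(S^3\setminus K)$, and $\partial E''$ is $\pi_1$-injective.

Let $E'$ be the exterior of $\cL'$ in $M'$. A regular neighbourhood of the union of $\partial E'$ and the annuli $S_i\cap E'$ is a circle bundle, with the meridians as fibres. Its base has no disc component, and its complement in $E'$ is $E''$. So $\Vol(E')=\Vol(E'')$ by (V1). Together with \eqref{eq:fill} this proves the theorem.
\end{proof}

\subsection{Grid diagrams of large volume}
A \emph{permutation braid} is a braid in which any two strands cross at most once and all crossings have the same sign. A \emph{round circle} is a circle in a level of a braid that surrounds a block of consecutive strands.

\begin{lem}\label{lem:arc}
Let $\beta_1,\beta_2$ be permutation braids on $n$ strands, of any signs. Add to the closure of $\beta_1\beta_2$ a total of $r$ disjoint round circles, lying in the two levels between the factors. The resulting link has arc index at most $C(n+r)$, for an absolute constant $C$.
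\end{lem}

\begin{proof}
It suffices to draw the link with $O(n+r)$ horizontal and vertical segments, the vertical ones passing over. Sorting by insertion draws a permutation braid so that each strand makes at most one horizontal jump, passing under the others. All jumps go to the left or all go to the right, according to the sign. The closing arcs need $O(n)$ segments.

At each of the two levels, let all strands make a parallel turn from vertical to horizontal, and then turn back. The corners of a block of consecutive strands are enclosed by a square that meets no other strand. This square passes under the block on one side and over it on another, so it is a round circle. Disjoint round circles give disjoint squares.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:grid}]
Let $\psi$ be the automorphism $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ of the torus, with eigenvalues $\lambda^{\pm1}$, $\lambda>1$. Let $R_1,R_2$ be its standard Markov partition, whose sides lie in the stable and unstable manifolds of $0$. We use coordinates $x$ and $y$ in the unstable and stable directions. For $k\geq 1$, the rectangles are cut into $O(\lambda^k)$ columns, of width comparable to $\lambda^{-k}$, which $\psi^k$ maps affinely onto rows.

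Let $P$ be the set of non-zero points of order dividing $q$. These points are periodic. So they lie in the interiors of the columns, and no two of them lie on a common stable or unstable leaf. We take $k$ and $q$ large with $q\ge\lambda^{2k}$, so that every column contains a point of $P$.

Let $N$ be the mapping torus of $\psi^k$, and let $\Lambda$ and $o$ be the suspensions of $P$ and $0$. Multiplication by $q$ shows that $N\setminus(\Lambda\cup o)$ is a cover of degree $q^2k$ of the figure-eight knot complement. Hence its volume is $2v_3q^2k$.

\emph{Step 1: a piece of large volume.} Let $H\subset N$ be the handlebody formed by the two boxes $R_a\times[-\frac14,\frac14]$ and one handle (column)$\times[\frac14,\frac34]$ for each column. Shrink all of these slightly, so that the handles are disjoint, $\Lambda\subset\mathrm{int}\,H$, and $o\cap H=\emptyset$.

Choose a pants decomposition $\mathcal{C}$ of $\partial H$ as follows. On the top of each box, take the boundary of each column, and the curves around the first $j$ columns for all $j\ge2$. On the bottom, take the curves around the first $j$ rows, for $j$ at least $2$ and smaller than the number of rows.

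Each curve of $\mathcal{C}$ bounds a horizontal disc in $H$ that $\Lambda$ crosses positively, at least once. The curve is therefore non-trivial in the fundamental group of a punctured fibre, and hence in $\pi_1(N\setminus\Lambda)$. Every essential simple curve in a pair of pants is boundary parallel. So by the loop theorem, the pants of $\partial H$ are $\pi_1$-injective in the exterior of $\Lambda\cup o\cup\mathcal{C}$. They split this exterior into $Y_0\subset H$ and $Y_1$.

The sets $H$, $\mathcal{C}$ and $o$ are cut out by $O(\lambda^k)$ affine planes in the charts $R_a\times[0,1]$, and the gluing is affine on each column. Cut along these planes, superimpose the subdivisions of faces that are glued, and cone off the cells. This triangulates $N$, with these sets as subcomplexes, using polynomially many simplices in $\lambda^k$. By (V3), $\frac12\Vol(DY_1)\le\lambda^{C_1k}$ for an absolute constant $C_1\ge2$.

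Given a large $q$, let $k=\lfloor\log q/(C_1\log\lambda)\rfloor$. By (V2) and Lemma \ref{lem:pants},
\begin{equation}\label{eq:piece}
\tfrac12\Vol(DY_0)\ge2v_3q^2k-q\ge c\,q^2\log q
\end{equation}
with an absolute constant $c>0$.

\emph{Step 2: an embedding into $S^3$.} Place $R_1$ and $R_2$ in the plane with disjoint $x$-ranges and disjoint $y$-ranges. Move every column onto its image row in two stages, through affine maps. First keep $x$ fixed and move its $y$-range to that of the row. Then keep $y$ fixed and move its $x$-range. The columns have disjoint $x$-ranges and the rows have disjoint $y$-ranges, so there are no collisions. The trace of this motion embeds $H$ into a standard solid torus in $S^3$. Let $K_q$ be the image of $\Lambda\cup\mathcal{C}$.

The image of $\Lambda$ is a closed braid on $q^2-1$ strands. It has no crossings in the $x$-projection during the first stage, and none in the $y$-projection during the second. Turning the direction of projection by a right angle creates a permutation braid. So this braid is a product of two permutation braids, and the curves of $\mathcal{C}$ are round circles between the factors. By Lemma \ref{lem:arc}, the arc index of $K_q$ is $O(q^2)$.

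Every curve of $\mathcal{C}$ has non-zero linking number with the image of $\Lambda$. So the pants of $\partial H$ are also $\pi_1$-injective in the exterior of $K_q$. Lemma \ref{lem:pants} and \eqref{eq:piece} give $\Vol(S^3\setminus K_q)\ge c\,q^2\log q$. As $q$ is any large integer, the proposition follows.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:A}]
We may assume $h>0$. Apply Theorem \ref{thm:B} to the links of Proposition \ref{prop:grid}. The resulting links satisfy
$$\Vol(M\setminus\cL)\ge\frac{c_1}{10}(h-\varepsilon)\,\per(\cL).$$
The sizes of the diagrams used tend to infinity, hence so does the number of components of $\cL$. Periods are bounded below, so $\per(\cL)\to\infty$. Thus we can take $c_*=c_1/10$.
\end{proof}

\section{The upper bound}\label{sec:upper}

Let $\cL_k$ be links of periodic orbits with $T_k=\per(\cL_k)\to\infty$ whose volume ratios tend to $\cV(\varphi)$. After passing to a subsequence we may assume $T_k\ge2^k$. We write $\cL=\cL_k$ and $T=T_k$, with $k$ large. Fix $\varepsilon>0$.

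From now on, $c$ and $C$ denote positive constants that do not depend on $k$. A quantity is \emph{negligible} if it is $O(T^{1-\eta})$ for some $\eta>0$.

\subsection{A transverse triangulation}

\begin{lem}\label{lem:tri}
There is a universal constant $C_0$ such that, for all small $\delta>0$, $M$ has a smooth triangulation with the following properties, which persist under small diffeomorphisms.
\begin{enumerate}[(i)]
\item All faces are transverse to the flow. In each tetrahedron, the flow carries the union of the entry faces homeomorphically onto the union of the exit faces, in time at most $\delta$.
\item An orbit segment of duration $\delta$ crosses faces at most $C_0$ times.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a metric in which the flow has unit speed. By \cite{BDG,DVW}, for small $\delta$ there is a triangulation by Riemannian simplices whose edge lengths lie between a universal multiple of $\delta$ and $\delta/4$, and whose thickness has a universal lower bound.

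Jiggle it as in \cite{Th2}: move the vertices, one at a time, by a small fraction of $\delta$, so that the flow makes an angle with every face that is bounded below independently of $\delta$. As $\delta\to0$, the rescaled tetrahedra become affine and the vector field becomes constant on each of them. This gives (i). A ball of radius $\delta$ meets a universally bounded number of faces, and a short orbit segment crosses each at most once. This gives (ii).
\end{proof}

Fix such a triangulation, with $\delta$ smaller than all periods. Identify each face with a Euclidean triangle. Let $W$ be the subset of the faces that consists of their boundaries and of the points whose orbit leaves the next tetrahedron through an edge. Away from $W$, the map $R$ that sends a point to the next face is smooth. We have $\|DR\|\le e^{\theta}$ for some $\theta>0$ that is uniform under small perturbations of the triangulation. Put
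$$\kappa=\min\{1,\varepsilon\delta/\theta\},\qquad \ell=T^{-1/4},\qquad \rho=\ell^{\kappa/2}.$$

Move the triangulation by a random small diffeomorphism, chosen so that the image of each point has bounded density. The expected time that $\cL$ spends within distance $r$ of the $1$-skeleton is at most $Cr^2T$. By Markov's inequality and the Borel--Cantelli lemma, we can fix a position such that, for all large $k$:
\begin{itemize}
\item $\cL$ stays at distance at least $T^{-2}$ from the $1$-skeleton;
\item $\cL$ spends time at most $r^{3/2}T$ within distance $r=\rho^{1/2}$ of the $1$-skeleton.
\end{itemize}
For the first item, note that a visit within distance $T^{-2}$ costs time at least $cT^{-2}$ within distance $2T^{-2}$.

Let $P$ be the intersection of $\cL$ with the faces, and $n=\#P$. Then
\begin{equation}\label{eq:n}
n\le2C_0T/\delta.
\end{equation}
Suppose that $p\in P$ is within distance $4\rho$ of $W$. Then its orbit spends time at least $cr$ within distance $r$ of the $1$-skeleton, within bounded time of $p$. Hence
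\begin{equation}\label{eq:zone}
\#\{p\in P\mid \mathrm{dist}(p,W)\le4\rho\}\le C\rho^{1/4}T,
\end{equation}
which is negligible.

The \emph{total curvature} of a piecewise smooth plane path is understood to include the angles at its corners.

\begin{lem}\label{lem:yomdin}
Let $I$ be a straight segment of length at most $\ell$ in a face, and let $i\ge0$. The arcs that make up $R^i(I)$ have total curvature at most $Ce^{(h+\varepsilon)\delta i}$ in all, and total length at most $C\ell^\kappa e^{(h+2\varepsilon)\delta i}$.
\end{lem}

\begin{proof}
Let $\hat\varphi$ be the induced flow on the bundle of directions normal to the flow. It acts on the circle fibres by homeomorphisms, so its entropy is $h$ by Bowen's inequality \cite{Bow}. Lift $I$ by its tangent direction to a curve $\hat I$. These lifts form a $C^\infty$-bounded family. So Yomdin's theorem \cite{Yo,Gr2} gives
$$\mathrm{length}\,\hat\varphi^t(\hat I)\le Ce^{(h+\varepsilon)t},$$
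uniformly in $I$.

A point of $I$ reaches its $i$-th face at a time $t\le\delta i$. Group the points according to $\lfloor t\rfloor$. Each group contributes to the tangent lift of $R^i(I)$ the image of a subset of $\hat\varphi^{\lfloor t\rfloor}(\hat I)$ under a holonomy with bounded derivative. Summing over $\lfloor t\rfloor$, the lift has length at most $Ce^{(h+\varepsilon)\delta i}$. This bounds both the length and the total curvature of $R^i(I)$.

The length is also at most $\ell e^{\theta i}$. The second estimate is the weighted geometric mean of these two bounds, with weights $1-\kappa$ and $\kappa$.
\end{proof}

\subsection{A presentation of the link group}
Let $\mathcal{N}$ be a regular neighbourhood of the $1$-skeleton, thin enough to miss $\cL$. Let $H$ be the complementary handlebody. For each face $f$, choose a disc $f'\subset f$ slightly larger than $f\cap H$.

By \cite{My}, we can add a knot to $\bigcup_f\partial f'$ to obtain a link $B$ with $M\setminus B$ irreducible. As $H$ is a regular neighbourhood of a graph, we may push this knot into $\mathcal{N}$. Up to making $\mathcal{N}$ thinner, the pair $(\mathcal{N},B)$ does not depend on $k$.

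Let $Y$ be the exterior of $\cL\cup B$, and $G=\pi_1(Y)$. Intersection with the discs $f'$ defines a class $y\in H^1(M\setminus B;\Z)$ that is positive on every component of $\cL$. So no component of $\cL$ lies in a ball in $M\setminus B$, and $Y$ is irreducible. Its boundary is disconnected, hence incompressible. By (V2), $\Vol(M\setminus\cL)\le\Vol(Y)$.

Divide each triangle $f\cap H$, by straight segments that miss $P$, into $O(\ell^{-2})$ convex \emph{cells} of diameter at most $\ell$. Let $V$ be the set of vertices. For each $p\in P$ add a loop at a vertex of its cell: it runs straight towards $p$, around a tiny triangle, and back. The resulting graph $\Gamma$ has $n+O(\ell^{-2})$ edges. Each edge is a polygon with at most five sides, all of length at most $\ell$. Here and below, segments are chosen generically so that they miss $P$. Attaching one $2$-cell to $\Gamma$ for each cell gives a model for the faces minus $P$.

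\begin{lem}\label{lem:word}
Let $\omega$ be a path in $(f\cap H)\setminus P$ with endpoints in $V$ and total curvature $\sigma$. Then $\omega$ is homotopic in $f\setminus P$, relative to its endpoints, to an edge path in $\Gamma$ of length at most $T^C(\sigma+1)$.
\end{lem}

\begin{proof}
Averaging over directions as in \cite{Mi}, we find a linear function that has at most $\sigma/\pi+1$ interior local extrema on $\omega$. An arc on which this function is monotone is homotopic to the polygon through its points at the heights of the points of $P$. This polygon has at most $n+1$ sides.

A straight segment meets $O(\ell^{-2})$ cells. In a cell, the word that represents it is read off from its crossings with the rays that continue the tails of the loops. It crosses each ray at most once.
\end{proof}

Let $\omega$ be a path in a face, with endpoints in $V$, at distance at least $\rho/4$ from $W$. For an endpoint $v$, fix a vertex $v^+$ of the cell containing $R(v)$. We write $\omega^+$ for the path $R\circ\omega$, extended at both ends by the straight segments to these vertices.

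Each tetrahedron minus $\cL$ retracts along the flow onto the union of its exit faces minus $P$. By van Kampen's theorem, $G$ is the fundamental group of a $2$-complex $X$ made of the following.
\begin{itemize}
\item The graph $\Gamma$ and the $2$-cells above.
\item For each tetrahedron, at most two edges that join its exit faces.
\item For each $v\in V$, a \emph{vertical} edge from $v$ through the next tetrahedron to a vertex on an exit face. If $v$ is at distance at least $\rho/4$ from $W$, this edge follows the orbit to $R(v)$ and then the segment to $v^+$.
\item For each edge $e$ of $\Gamma$, a \emph{main} $2$-cell. It identifies $e$, up to the vertical edges at its ends, with an edge path $w_e$ in the exit faces of the next tetrahedron. If $e$ is at distance at least $\rho/4$ from $W$, then $w_e$ lies in one face and is homotopic there to $e^+$.
\item A bounded number of further cells that account for $\mathcal{N}\setminus B$.
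\end{itemize}
The number of vertices of $X$, and the number of edges outside $\Gamma$, are $O(\ell^{-2})$ and hence negligible.

All attaching maps can be chosen of length at most $T^C$. Indeed, up to vertical edges and a bounded number of the further edges, they are made of boundedly many curves of bounded length and total curvature in the exit faces of tetrahedra. Since $P$ stays at distance $cT^{-2}$ from the $1$-skeleton, after a homotopy such a curve passes from one face to another at most $CT^2$ times. Then Lemma \ref{lem:word} applies. It follows that every submatrix of the boundary matrix $\partial_2$ has operator norm at most $T^C$.

The class $y$ is represented on the first four kinds of cells by the cocycle that is $1$ on vertical edges and $0$ on the other edges. Choose lifts of the cells at which a primitive of this cocycle vanishes. Then the block of $\partial_2$ formed by the main rows and the columns of $\Gamma$ is
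$$I-A,$$
where $A$ sends $e$ to the $\Gamma$-part of $w_e$. Every group element that occurs in $A$ satisfies $y=1$.

\subsection{Powers of $A$}
Put $s=\lceil\log T\rceil^2$ and $b=(h+3\varepsilon)\delta$.

\begin{prop}\label{prop:powers}
There is a matrix $\Psi$ with $\|\Psi\|\le T^Ce^{bs}$ such that $A^s-\Psi$ has negligible rank.
\end{prop}

\begin{proof}
Consider the $\Z G$-module of $1$-chains of the preimage of $\Gamma$ in the universal cover. Let $\mathcal{S}$ be the submodule generated by the boundaries of the $2$-cells in the faces, and by all edges in cells that come within distance $3\rho$ of $W$. By \eqref{eq:zone}, it has a negligible number of generators.

A lifted path $\omega$ in a face minus $P$, with endpoints over $V$, defines a chain $[\omega]$ modulo $\mathcal{S}$. If $\omega$ stays within distance $3\rho$ of $W$, then $[\omega]\equiv0$. If $\omega$ stays at distance at least $\rho/2$ from $W$, it can be homotoped into $\Gamma$ within the cells that it meets, and $R$ is continuous on these cells. In that case
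\begin{equation}\label{eq:plus}
[\omega]A\equiv[\omega^+]\pmod{\mathcal{S}+\mathcal{S}A}.
\end{equation}

Fix an edge $e$ of $\Gamma$. We define finite collections $\Omega_i$ of lifted paths, starting from $\Omega_0=\{e\}$. To pass from $\Omega_i$ to $\Omega_{i+1}$, treat each $\omega\in\Omega_i$ as follows.
\begin{enumerate}
\item Cut $\omega$ greedily into subpaths, each of which either stays within distance $2\rho$ of $W$ or stays at distance at least $\rho$ from $W$. Every subpath except the last reaches both distances. So there are at most $\mathrm{length}(\omega)/\rho$ cuts.
\item At each cut, insert a straight segment to a vertex of its cell and back, so that all subpaths have endpoints over $V$.
\item Discard the subpaths of the first kind. Replace each remaining subpath $\omega'$ by $(\omega')^+$.
\end{enumerate}
By \eqref{eq:plus} and induction,
\begin{equation}\label{eq:cong}
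eA^i\equiv\sum_{\omega\in\Omega_i}[\omega]\pmod{\mathcal{S}+\mathcal{S}A+\dots+\mathcal{S}A^i}.
\end{equation}

The paths of $\Omega_i$ consist of pieces of iterated images of straight segments of length at most $\ell$. Let $m_0\le5$ be the number of sides of $e$. Let $m_{i+1}$ be the number of segments inserted in passing from $\Omega_i$ to $\Omega_{i+1}$, and let $c_i$ be the number of cuts in this step. By Lemma \ref{lem:yomdin} and $\ell^\kappa=\rho^2$,
$$c_i\le C\rho\sum_{j\le i}m_j\,e^{(h+2\varepsilon)\delta(i-j)}.$$
Moreover $\#\Omega_{i+1}\le1+\sum_{j\le i}c_j$, so
$$m_{i+1}\le2c_i+2\,\#\Omega_{i+1}\le2+4\sum_{j\le i}c_j.$$
Suppose that $m_j\le5e^{bj}$ for all $j\le i$. Since $b>(h+2\varepsilon)\delta$, the first inequality gives $c_j\le C\rho e^{bj}$ for $j\le i$. The second then gives $m_{i+1}\le2+C\rho e^{bi}$, with $C$ independent of $i$. As $\rho\to0$, for large $k$ we obtain $m_i\le5e^{bi}$ for all $i$.

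Corners occur only where a segment was attached. By Lemma \ref{lem:yomdin} again, the number of paths in $\Omega_s$ and the sum of their total curvatures are therefore at most $Ce^{bs}$. By Lemma \ref{lem:word}, the right-hand side of \eqref{eq:cong} for $i=s$ is represented by a chain of $\ell^1$-norm at most $T^Ce^{bs}$.

Let this chain be the row $e$ of $\Psi$. Then $\|\Psi\|\le T^Ce^{bs}$. All rows of $A^s-\Psi$ lie in $\sum_{i\le s}\mathcal{S}A^i$, which has a negligible number of generators.
\end{proof}

\subsection{Proof of the upper bound in Theorem \ref{thm:A}}
For $|\zeta|=1$, the substitution $\gamma\mapsto\zeta^{y(\gamma)}\gamma$ is a trace-preserving automorphism of the von Neumann algebra of $G$. It preserves ranks, norms and determinants, and it turns $I-A$ into $I-\zeta A$. So the kernels of all the operators $I-\zeta A$ have the same dimension. These kernels are eigenspaces of $A$ for distinct eigenvalues, so their dimensions add up, and they must all vanish. Thus the main rows of $\partial_2$ are independent.

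Complete them to a square matrix $\Delta$ as in Lemma \ref{lem:det}. Its size is $g=n+o(T)$. Only negligibly many rows are added, negligibly many columns of $\Gamma$ are deleted, and negligibly many columns lie outside $\Gamma$. Pad $A$ and $\Psi$ with zeros to size $g$. After reordering the columns, $\Delta$ differs from $I-A$ only in a negligible number of rows and columns.

Let $\Delta_\zeta$ be the image of $\Delta$ under the substitution above, and put
$$\Pi=\prod_{\zeta^s=1}\Delta_\zeta$$
in any order. Then $\det\Pi=(\det\Delta)^s$ and $\|\Pi\|\le T^{Cs}$. Each factor differs from $I-\zeta A$ by a matrix of negligible rank, and $\prod_{\zeta}(I-\zeta A)=I-A^s$. Since $s$ is only a power of $\log T$, Proposition \ref{prop:powers} shows that $\Pi-(I-\Psi)$ has negligible rank $r'$.

Hence $\Pi$ has norm at most $1+\|\Psi\|$ on an invariant subspace for the group action of codimension at most $r'$. So the spectral measure of $|\Pi|$ gives mass at most $r'$ to $(1+\|\Psi\|,\infty)$. It follows that
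$$s\log\det\Delta\le g\log(1+\|\Psi\|)+r'Cs\log T\le g\,(bs+C\log T)+r'Cs\log T.$$
Dividing by $s$ gives $\log\det\Delta\le bn+o(T)$. By Lemma \ref{lem:det} and \eqref{eq:n},
$$\Vol(M\setminus\cL)\le6\pi bn+o(T)\le12\pi C_0(h+3\varepsilon)\,T+o(T).$$
Since $\varepsilon$ was arbitrary, $\cV(\varphi)\le12\pi C_0\,h$. This completes the proof of Theorem \ref{thm:A}. \qed

\end{document}
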